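\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\QT}{\mathrm{QT}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\hK}{\widehat{\mathrm{K}}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oo}[2]{\mathopen{]}#1,#2\mathclose{[}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\sect}[1]{\bigskip\par{\bf #1.}\ \ }
\newcommand{\thm}[2]{\medskip\par\noindent{\bf #1.}\ \ {\it #2}\par}

\begin{document}

\title{K-theory, traces, and the Cuntz semigroup for non-simple C*-algebras of stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
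The Cuntz semigroup of a separable pure C*-algebra of stable rank one, with arbitrary ideal structure, is calculated from K-theory and traces. The calculation is extended to inductive limits of one-dimensional NCCW complexes, and it yields a classification of all AI algebras, simple or not, by K$_0$ and traces. The pairing between K$_0$ and traces which is used is finer than the usual one. A continuum of AI algebras is constructed which shows that the usual pairing is not enough.
\end{abstract}

\sect{1}
In [5], Brown, Perera, and Toms showed that the Cuntz semigroup of a simple, unital, exact, finite, $\mathcal Z$-stable C*-algebra is determined by its projections and its traces. For non-simple algebras the Cuntz semigroup has become a classifying invariant in its own right. Ciuperca and Elliott proved in [6] that it classifies all approximate interval (AI) algebras, and Robert [16] extended this to inductive limits of one-dimensional noncommutative CW (NCCW) complexes with trivial K$_1$.

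Simple AI algebras had been classified by K$_0$ and traces in [9]. Ciuperca and Elliott asked whether the Cuntz semigroup of an arbitrary AI algebra can be calculated from data of this kind ([6], Section 2), and the problem of describing the Cuntz semigroup of a non-simple algebra in such terms was raised again in [10]. The published answers known to us all restrict the ideal structure or the supply of projections. They concern real rank zero [15], the purely non-compact part of the semigroup [10], algebras $\rC_0(X,A)$ with $A$ simple [21], and comparison in certain algebras with one ideal [11]. AI algebras with the ideal property were classified in [20] and [13]. Recently the cone of traces was shown to classify separable nuclear algebras after stabilization by the compact operators and the Razak--Jacelon algebra [14], an operation which removes all K-theory.

In this paper the problem is solved, in the case of stable rank one, with no restriction on the ideals. The answer has two parts.

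The usual data are not sufficient. There is a continuum of non-isomorphic AI algebras with the same traces, the same K-theory for all subquotients, and the same pairings (Theorem 10.1). What these data miss is the following. A projection modulo an ideal $J$ has a trace which is defined up to the trace of an element of the \emph{Pedersen ideal} of $J$, whereas the usual pairing retains it only up to the trace of an element of $J$.

Once this finer pairing is included, nothing else is missing. We give an explicit formula for the Cuntz semigroup of any separable pure C*-algebra of stable rank one, in particular of any $\mathcal Z$-stable one (Theorem 4.1). For inductive limits of one-dimensional NCCW complexes, which need not be pure, one must know in addition which traces are integer valued (Theorem 9.1). For AI algebras this is automatic, and so all AI algebras are classified by K$_0$ and traces (Theorem 11.1). We treat isomorphisms only, and make no claim about higher stable rank.

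\sect{2}
Let us first recall what is needed concerning the Cuntz semigroup. Throughout, $A$ is a separable C*-algebra of stable rank one, $\tA$ is $A$ with a new unit adjoined, and ideals are closed and two-sided. It is convenient to work in Robert's augmented semigroup $R=\Cu^\sim(A)$ ([16], Section 3). Its elements are the formal differences $X-n[1]$, where $X\in\Cu(\tA)$ has finite image $n$ in $\Cu(\mathbb C)=\{0,1,\dots,\infty\}$. One has $X-n[1]\le Y-m[1]$ when $X+m[1]\le Y+n[1]$. The following properties are inherited from $\Cu(\tA)$.

\begin{itemize}
\item[(a)] Increasing sequences have suprema, every element is the supremum of a sequence increasing for compact containment $\ll$, and both suprema and $\ll$ are compatible with addition [8]. The positive elements form $\Cu(A)$. The compact elements ($x\ll x$) are exactly the invertible ones, and form the ordered group $\rK_0(A)$ ([4], [16]).
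\item[(b)] If $x+z\le y+z'$ and $z'\ll z$, then $x\le y$ ([19], Theorem 4.3).
\item[(c)] If $x'\ll x$, there is $w$ with $x'+w\le0\le x+w$. (Apply Lemma 7.2 of [19] below a large multiple of $[1]$.)
\item[(d)] Let $J$ be an ideal and let $\omega_J$ denote the largest element of $\Cu(J)\subseteq\Cu(A)$. The map $\pi_J:R\to\Cu^\sim(A/J)$ is surjective, and $\pi_Jx\le\pi_Jy$ if and only if $x\le y+\omega_J$ [7].
\item[(e)] Finite infima exist, and $(x\wedge y)+z=(x+z)\wedge(y+z)$ ([1], Theorem 3.8).
\end{itemize}

The notation $c\ll\omega_J$ will be used only for positive $c$. A positive element $a$ of $J\otimes\cK$ belongs to the Pedersen ideal exactly when $[a]\ll\omega_J$.

If $U$ is an open subset of the spectrum of a commutative subalgebra of $\tA\otimes\cK$, denote by $\cl U$ the Cuntz class of a positive function with open support $U$. We have
\begin{equation}\tag{2.1}
\cl U+\cl V=\cl{U\cup V}+\cl{U\cap V}.
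\end{equation}
Indeed, let $u$ and $v$ be positive functions with open supports $U$ and $V$. The matrix $(u^2+v^2)^{-1/2}\left(\begin{smallmatrix}u&v\\ v&-u\end{smallmatrix}\right)$ carries the Hilbert module $\rC_0(U)\oplus\rC_0(V)$ isometrically onto $\rC_0(U\cup V)\oplus\rC_0(U\cap V)$.

By a \emph{trace} we shall mean a lower semicontinuous 2-quasitrace on $A\otimes\cK$ with values in $[0,\infty]$; for exact $A$ this is a trace in the ordinary sense. The traces form a compact cone $\QT(A)$. Their dimension functions $d_\tau$ are the additive maps $\Cu(A)\to[0,\infty]$ preserving zero, order, and increasing suprema [10]. For $x\in\Cu(A)$ and $a\in(A\otimes\cK)_+$, write
\[
\widehat x(\tau)=d_\tau(x),\qquad \bar a(\tau)=\tau(a)=\int_0^\infty d_\tau[(a-t)_+]\,dt .
\]
Denote by $L(A)$ the set of suprema of increasing sequences of functions of the form $\widehat x/n$. By [17] (Lemma 2.2.5, Proposition 3.1.1, and Theorem 3.2.1), $L(A)$ has the properties in the first sentence of (a), it depends only on the topological cone $\QT(A)$, and
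\begin{equation}\tag{2.2}
x'\ll x\ \text{ and }\ 0<\alpha<\beta\quad\text{imply}\quad \alpha\,\widehat{x'}\ll\beta\,\widehat x .
\end{equation}

The ideals of $A$ correspond to the traces with values in $\{0,\infty\}$. The \emph{support} of $h\in L(A)$ is the ideal $J$ such that $\infty\cdot h=\widehat{\omega_J}$. Every $k\ll\widehat{\omega_J}$ is then majorized by a finite multiple of $h$. Denote by $T(J)$ the cone of traces of $J$ which are finite on every $c\ll\omega_J$; extension by $\infty$ makes this a subcone of $\QT(A)$. A function with support $J$ depends only on the restriction of a trace to $J$, and it is infinite unless this restriction belongs to $T(J)$.

Denote by $P(J)$ the set of $f\in L(A)$ such that, for some $k\ll\widehat{\omega_J}$, one has $f\le k$ and $f\ll f+\eps k$ for all $\eps>0$. (These play the part of continuous functions with compact support in $J$.) Thus
\begin{equation}\tag{2.3}
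f\ll f+h\qquad\text{if } f\in P(J)\text{ and }\supp h=J .
\end{equation}
If $[a]\ll\omega_J$, then $\bar a\in P(J)$. To see this, suppose $\|a\|\le1$, choose $[a]\ll c\ll\omega_J$, and put $y_i=[(a-i/n)_+]$. Then $\sum_0^{n-1}y_i\ll 2c+\sum_1^{n-2}y_i$, and so (2.2) and the Riemann sums for $\bar a$ give $\bar a\ll\bar a+5\widehat c/n$. Let $\Aff(J)$ be the real vector space of functions on $T(J)$ spanned by $P(J)$. All of these objects are determined by the topological cone $\QT(A)$.

Finally, $A$ is \emph{pure} if $\Cu(A)$ is almost unperforated and almost divisible. This is the case if $A$ is $\mathcal Z$-stable ([18], [3]). In a pure algebra, $2\widehat x\le\widehat y$ implies $x\le y$, and there is an additive map $z:L(A)\to\Cu(A)$ such that
\begin{equation}\tag{2.4}
\widehat{z(h)}=h,\qquad z(h)\le x\iff h\le\widehat x\quad(x\in\Cu(A))
\end{equation}
([10], Proposition 6.2 and Theorem 6.6; [3], Section 7.5). It follows from (2.4) that $z$ preserves increasing suprema and $\ll$, and that $z(h)$ generates the ideal $\supp h$.

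\sect{3}
Let us now describe the invariant. For an ideal $J$, let $E(J)$ be the set of positive contractions $a\in\tA\otimes\cK$ such that $a-a^2$ belongs to the Pedersen ideal of $J\otimes\cK$. Define $\hK(J)$ to be the abelian group generated by the group $\Aff(J)$ and symbols $[a]_J$, $a\in E(J)$, subject to the relations
\begin{itemize}
\item[(i)] $[x^*x]_J=[xx^*]_J$, $\ [1]_J=0$, and $[a+b]_J=[a]_J+[b]_J$ if $ab=0$;
\item[(ii)] $[a]_J-[b]_J=\overline{(a-b)_+}-\overline{(a-b)_-}$ if $a$ and $b$ commute and $a-b$ belongs to the Pedersen ideal of $J\otimes\cK$.
\end{itemize}
An element $a\in E(J)$ is a projection modulo $J$. Denote by $n(a)$ the rank of its scalar part, and put $p[a]_J=[\pi_J(a)]-n(a)[1]\in\rK_0(A/J)$. By Theorem 5.1, below, the sequence
\[
0\longrightarrow\Aff(J)\longrightarrow\hK(J)\stackrel{p}{\longrightarrow}\rK_0(A/J)\longrightarrow0
\]
is exact. For $I\subseteq J$ there is an obvious map $\hK(I)\to\hK(J)$, compatible with these sequences, and we shall usually not distinguish an element from its image.

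The invariant $\Inv(A)$ consists of the cone $\QT(A)$, this system of extensions, and the order on the groups $\rK_0(A/J)$. An isomorphism $\Inv(A)\to\Inv(B)$ is an isomorphism of the topological cones together with isomorphisms of the groups $\hK(J)$. The former identifies the ideals of $A$ and $B$ and the spaces $\Aff(J)$. The latter are required to extend these identifications, to commute with the maps $\hK(I)\to\hK(J)$, and to induce order isomorphisms of the groups $\rK_0(A/J)$.

Since $\Aff(J)$ is divisible, each of the extensions splits. All that is recorded beyond K$_0$ and traces is therefore the family of connecting maps, and this is the finer pairing referred to above. If $A$ is simple there is just one such map, the pairing $\hK(0)=\rK_0(A)\to\Aff(A)=\hK(A)$. The construction is similar in spirit to differential K-theory, and to the group $\rK_1^\Delta$ of Gabe and Miller [12], which is also built on the Pedersen ideal.

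\sect{4}
The Cuntz semigroup will be obtained from $\Inv(A)$ by forming differences and completing. Let $\Sigma$ be the set of pairs $s=(g,h)$ with $h\in L(A)$ and $g\in\hK(\supp h)$. It is a monoid under coordinatewise addition, the first coordinates being added in $\hK(\supp(h+h'))$.

For $k\in L(A)$ and $s=(g,h)\in\Sigma$, with $J=\supp h$, write $k\preceq s$ if the following two conditions hold.
\begin{itemize}
\item The class $p(g)\in\rK_0(A/J)$ is positive. There is then a smallest ideal $I\supseteq J$ modulo which $p(g)$ vanishes, and the image of $g$ in $\hK(I)$ belongs to $\Aff(I)$.
\item There is $h'\in L(A)$ with support $I$ such that $k\le h'$ and $h'=g+h$ on $T(I)$.
\end{itemize}
The formal difference of $s\in\Sigma$ and $h\in L(A)$ will be represented by the set
\[
U(s,h)=\{(t,k)\in\Sigma\times L(A):\ k'+h\preceq s+t\text{ for some }k'\gg k\}.
\]
Denote by $\cU$ the collection of unions $\bigcup_nU(s_n,h_n)$, where for each $n$ there is $h_n'\ll h_n$ with $U(s_n,h_n')\subseteq U(s_{n+1},h_{n+1})$. This collection is constructed from $\Inv(A)$ alone.

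\thm{Theorem 4.1}{Let $A$ be a separable pure C*-algebra of stable rank one. Then $\Cu^\sim(A)$ is isomorphic to $\cU$, ordered by inclusion, the sum of $U$ and $V$ being the smallest member of $\cU$ which contains $U+V$. The semigroup $\Cu(A)$ is the positive cone.

In particular, if $B$ is a second such algebra, then every isomorphism $\Inv(A)\to\Inv(B)$ induces an isomorphism $\Psi:\Cu^\sim(A)\to\Cu^\sim(B)$. If $x$ is positive then $\widehat{\Psi x}=\widehat x$. If $\pi_Jx$ belongs to $\rK_0(A/J)$, then $\pi_J\Psi x$ is the corresponding element of $\rK_0(B/J)$.}

\begin{proof}
By Theorem 7.1, below, there is an additive map $\sigma:\Sigma\to R$ such that $\pi_J\sigma(g,h)=p(g)$ for $J=\supp h$, $\sigma(0,h)=z(h)$, and
\[
z(k)\le\sigma(s)\iff k\preceq s .
\]
By Theorem 8.1, below, whenever $x'\ll x$ in $R$ there are $s\in\Sigma$ and $h_0\ll h_1$ in $L(A)$ with
\begin{equation}\tag{4.1}
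x'+z(h_1)\le\sigma(s)\le x+z(h_0).
\end{equation}
For $x\in R$, put
\[
U(x)=\{(t,k):\ z(k')\le x+\sigma(t)\text{ for some }k'\gg k\}.
\]
The map $x\mapsto U(x)$ is increasing and takes increasing suprema into unions, since one may interpolate $k\ll k''\ll k'$. Moreover, $U(x)+U(y)\subseteq U(x+y)$ and $U(\sigma(s))=U(s,0)$.

Let us show that this map is an order embedding. Given $x'\ll x$, choose $w$ with $x'+w\le0\le x+w$, and then $w'\ll w$ with $0\le x+w'$. Applying (4.1) to $w'\ll w$, we find $t$ and $k\ll k'$ with $w'+z(k')\le\sigma(t)\le w+z(k)$. Hence
\begin{equation}\tag{4.2}
(t,k)\in U(x)\qquad\text{and}\qquad x'+\sigma(t)\le z(k).
\end{equation}
If $(t,k)\in U(u)$, then for some $k''\gg k$ we have $x'+z(k'')\le x'+u+\sigma(t)\le u+z(k)$, and so $x'\le u$ by (b). Thus $U(x)\subseteq U(u)$ implies $x\le u$.

Adding the relations (4.2) for $x'\ll x$ and for $y'\ll y$, we see in the same way that $U(x)+U(y)\subseteq U(u)$ implies $x+y\le u$. This gives the description of the sum.

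It remains to identify the range. Let us note three facts.
\begin{itemize}
\item[(1)] If $x+z(h)\le\sigma(s)$, then $U(x)\subseteq U(s,h)$. Indeed, $z(k')\le x+\sigma(t)$ implies $z(k'+h)\le\sigma(s+t)$.
\item[(2)] If $\sigma(s)\le x+z(h_0)$ and $h_0\ll h$, then $U(s,h)\subseteq U(x)$. Indeed, $z(k')+z(h)\le\sigma(s+t)\le x+\sigma(t)+z(h_0)$ implies $z(k')\le x+\sigma(t)$ by (b).
\item[(3)] If $h'\ll h$ and $s\in\Sigma$, there is $y\in R$ with $U(s,h)\subseteq U(y)\subseteq U(s,h')$. Indeed, choose $w$ with $z(h')+w\le0\le z(h)+w$, and put $y=\sigma(s)+w$. The second inclusion holds by (1). The first holds because $z(k'+h)\le\sigma(s+t)$ implies $z(k')\le z(k'+h)+w\le y+\sigma(t)$.
\end{itemize}
Let $x$ be the supremum of $x_1\ll x_2\ll\cdots$. By (4.1), (1), and (2), there are $s_n$ and $h_n'\ll h_n$ with
\[
U(x_n)\subseteq U(s_n,h_n)\subseteq U(s_n,h_n')\subseteq U(x_{n+1}),
\]
and so $U(x)\in\cU$. Conversely, given a sequence as in the definition of $\cU$, choose $y_n$ for $s_n$ and $h_n'\ll h_n$ by (3). The sets $U(y_n)$ increase, hence so do the elements $y_n$, and $U(\sup y_n)=\bigcup U(s_n,h_n)$.

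The isomorphism $\Psi$ obtained in this way commutes with $\sigma$, and hence with $z$. It preserves $\widehat x$ by (2.4), and it preserves $\omega_J=z(\widehat{\omega_J})$. Finally, for $g\in\hK(J)$ the element $\sigma(g,\widehat{\omega_J})$ absorbs $\omega_J$. So by (d), $\pi_Jx=p(g)$ if and only if $x+\omega_J=\sigma(g,\widehat{\omega_J})$. This proves the last assertion.
\end{proof}

\sect{5}
A trace on $J$ may well be infinite on every lifting of a projection of $A/J$. Nevertheless, it can be used to compare two such liftings, as we shall now explain. Purity is not needed here.

Let $R_J$ be the set of $x\in R$ such that $\pi_Jx$ is compact. It is the union of the \emph{fibres} of $\pi_J$ over the elements of $\rK_0(A/J)$. Say that $x\in R_J$ is \emph{bounded} if it is compactly contained in an element of its own fibre. Every element of $R_J$ is the supremum of a $\ll$-increasing sequence of bounded elements of its fibre. If $x$ is bounded and $\pi_Jx\le\pi_Jy$, then by (d) we have $x\le y+c$ for some $c\ll\omega_J$.

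Let $\tau\in T(J)$. If $\pi_Jw=0$, choose $c\ll\omega_J$ with $w+c\ge0$. Then $w+c\in\Cu(J)$, and we put
\[
d_\tau(w)=d_\tau(w+c)-d_\tau(c)\in\mathopen{]}-\infty,\infty].
\]
This does not depend on $c$. It is additive, preserves order and increasing suprema, and is finite on bounded elements.

By a \emph{rank function} on $R_J$, over $\tau$, let us mean an additive map $\lambda:R_J\to\mathopen{]}-\infty,\infty]$ which is finite on bounded elements and agrees with $d_\tau$ on the fibre over $0$. Adding a bounded element of the opposite fibre, one sees that $\lambda$ preserves order and increasing suprema within each fibre. If $I\subseteq J$, then $\lambda$ restricts to a rank function on $R_I$. Whenever $\lambda$ and $\tau$ appear together, $\lambda$ is understood to lie over $\tau$.

Rank functions exist over every $\tau\in T(J)$. To see this, let $G$ be the enveloping group of the monoid of bounded elements. On the kernel of $G\to\rK_0(A/J)$ there is a well defined homomorphism $x-y\mapsto d_\tau(x+w)-d_\tau(y+w)$, where $w$ is any bounded element of the fibre opposite to that of $x$ and $y$. Since $\mathbb R$ is divisible, it extends to a homomorphism $\lambda$ on $G$. For unbounded $x$, put $\lambda(x)=d_\tau(x+w)-\lambda(w)$.

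For $a\in E(J)$ and $0<t<1$, put $x_t(a)=[(a-t)_+]-n(a)[1]$. These are bounded elements of the fibre over $p[a]_J$, and
\begin{equation}\tag{5.1}
x_t(a)\le x_s(a)\le x_t(a)+[a-a^2]\qquad(0<s\le t<1).
\end{equation}

\thm{Theorem 5.1}{Every rank function $\lambda$ on $R_J$ determines a homomorphism $\lambda:\hK(J)\to\mathbb R$ by
\[
\lambda[a]_J=\int_0^1\lambda(x_t(a))\,dt,\qquad\lambda(f)=f(\tau)\quad(f\in\Aff(J)).
\]
The sequence $0\to\Aff(J)\to\hK(J)\to\rK_0(A/J)\to0$ is exact, and every element of $\hK(J)$ has the form $[a]_J+f$.}

\begin{proof}
The integral is finite by (5.1), and it respects the relations (i). Let $a$ and $b$ be as in (ii). In the spectrum of $\rC^*(a,b)$, let $O$ be the open support of $(a-a^2)+(b-b^2)+|a-b|$. Then $\cl O\ll\omega_J$, and so $\tau$ defines a finite measure $\mu$ on $O$. The sets $U=\{a>t\}$ and $V=\{b>t\}$ agree outside $O$, and hence by (2.1)
\[
\cl U+\cl{V\cap O}=\cl{U\cup V}+\cl{U\cap V\cap O}=\cl V+\cl{U\cap O}.
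\]
Therefore $\lambda(x_t(a))-\lambda(x_t(b))=\mu(U\cap O)-\mu(V\cap O)$. Integration over $t$ gives $\int_O(a-b)\,d\mu$, as required by (ii). This proves the first statement, and with it the injectivity of $\Aff(J)\to\hK(J)$.

The map $p$ is surjective. Indeed, lift a projection to a positive contraction, and apply to this a continuous function equal to $0$ near $0$ and to $1$ near $1$.

Suppose that $p[a]_J=p[b]_J$, and let us show that $[a]_J\equiv[b]_J$ modulo $\Aff(J)$. After adding copies of $1$, we may suppose that $n(a)=n(b)$. By cancellation, $a$ and $b$ are then equivalent projections modulo $J$, and so $[b]\le[(a-\frac12)_+]+\omega_J$. Hence, after moving $a$ into a corner, there is a positive contraction $e$ in the Pedersen ideal of $J\otimes\cK$, orthogonal to $a$, such that $(b-\frac14)_+\precsim(a+e-\frac12)_+$. It follows that there is $x$ with $x^*x=2(b-\frac12)_+$ and with $xx^*$ in the hereditary subalgebra generated by $(a+e-\frac12)_+$.

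The element $a'=\min(2(a+e),1)$ acts as a unit on $xx^*$. Both $a'$ and $xx^*$ belong to $E(J)$, and their images modulo $J$ are equivalent projections, one below the other. By finiteness, $d=a'-xx^*$ belongs to $J\otimes\cK$. Since
\[
d-d^2=(a'-a'^2)+(xx^*-(xx^*)^2),
\]
we have $[d]\le[d-d^2]+[(d-\frac12)_+]\ll\omega_J$. So by (i) and (ii),
\[
[a]_J\equiv[a+e]_J\equiv[a']_J\equiv[xx^*]_J=[x^*x]_J\equiv[b]_J .
\]
This proves exactness in the middle. The last statement follows, since every element of $\rK_0(A/J)$ has the form $p[a]_J$.
\end{proof}

\sect{6}
In this section and the next two, $A$ is pure. The following form of strict comparison applies to elements which are not known in advance to be positive.

\thm{Theorem 6.1}{Let $h\in L(A)$ have support $I$, and let $w\in R$ satisfy $\pi_Iw=0$ and $d_\tau(w)\ge h(\tau)$ for all $\tau\in T(I)$. Suppose that, for some $c\ll\omega_I$, the element $w+c$ is positive and generates $I$. Then $z(h)\le w$.}

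\begin{proof}
Choose $f\in P(I)$ with $f\ge2\widehat c$. (If $c\le[(b-\eps)_+]$ with $b\in(I\otimes\cK)_+$, take $f=\bar a$ for a suitable function $a$ of $b$ vanishing near $0$.) Then $c\le z(f)$, and so $y=w+z(f)$ is positive and generates $I$.

We have $\widehat y\ge f+h$ at every trace. If the restriction of the trace to $I$ belongs to $T(I)$ this is the hypothesis, and otherwise $\widehat y$ is infinite. Hence by (2.4), for $0<\eps<1$,
\[
z((1-\eps)h)+z(f+\eps h)\le w+z(f).
\]
By (2.3), $z(f)\ll z(f+\eps h)$. So $z((1-\eps)h)\le w$ by (b), and we let $\eps$ tend to $0$.
\end{proof}

Say that $y\in R_J$ is \emph{$J$-full} if $y\ge y_1+d$, with $y_1$ in the same fibre as $y$ and $d\in\Cu(J)$ generating $J$.

\thm{Corollary 6.2}{Let $x$ and $y$ lie in the same fibre of $R_J$, with $y$ $J$-full, and let $h$ have support $J$. If $\lambda(x)+h(\tau)\le\lambda(y)$ for every rank function $\lambda$, then $x+z(h)\le y$.}

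\begin{proof}
Let $x'\ll x$ lie in the same fibre, and choose $w$ with $x'+w\le0\le x+w$. Then $w$ lies in the opposite fibre, and $d_\tau(y+w)\ge d_\tau(x+w)+h(\tau)\ge h(\tau)$. If $c\ll\omega_J$ is such that $y_1+w+c\ge0$, then $y+w+c\ge d$ generates $J$. By Theorem 6.1, $z(h)\le y+w$, and so $x'+z(h)\le y$. Now pass to the supremum over $x'$.
\end{proof}

\sect{7}
The next result is the existence statement which was used in the proof of Theorem 4.1. The difficulty is that a Cuntz class lifting a projection has a jump in its rank, which cannot simply be subtracted away. We shall place the jump at many different levels and take the infimum.

\thm{Theorem 7.1}{Let $s=(g,h)\in\Sigma$, and put $J=\supp h$. There is a unique $\sigma(s)\in R_J$ such that
\begin{itemize}
\item[\rm(1)] $\pi_J\sigma(s)=p(g)$;
\item[\rm(2)] $\lambda(\sigma(s))=\lambda(g)+h(\tau)$ for every rank function $\lambda$ on $R_J$;
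\item[\rm(3)] $\sigma(s)=y+z(k)$ for some $y\in R_J$ and some $k$ with support $J$.
\end{itemize}
The map $\sigma$ is additive, $\sigma(0,h)=z(h)$, and $z(k_0)\le\sigma(s)$ if and only if $k_0\preceq s$.}

\begin{proof}
An element with property (3) is $J$-full. So by Corollary 6.2, any two elements with the three properties majorize each other. Additivity and the equation $\sigma(0,h)=z(h)$ follow from this uniqueness, since rank functions restrict to smaller ideals.

Let us prove existence. We shall omit $\tau$ from the notation, and write $\alpha\approx_\eps\beta$ to mean that $\alpha\le\beta+\eps h$ and $\beta\le\alpha+\eps h$.

First, for $f\in\Aff(J)$ and $\eps>0$ there is $w$ in the fibre over $0$ with
\begin{equation}\tag{7.1}
f\le\lambda(w)\le f+\eps h\qquad\text{for all }\lambda .
\end{equation}
Indeed, write $f=f_1-f_2$ with $f_1,f_2\in P(J)$. By (2.3) and (c), there is $w_0$ with $z(f_2)+w_0\le0\le z(f_2+\eps h)+w_0$. Take $w=z(f_1+\eps h)+w_0$.

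Second, let $a\in E(J)$, and write $x_t=x_t(a)$ and $c=[a-a^2]$. Recall that $\widehat c$ is majorized by a multiple of $h$. Choose $0<t_0<\dots<t_n<1$. Let $a_j$ be obtained from $a$ by the function which is $0$ up to $t_{j-1}$, is $1$ from $t_j$ on, and is linear in between. Then
\[
\lambda(x_{t_j})\le\lambda[a_j]_J\le\lambda(x_{t_{j-1}}),\qquad[a]_J-[a_j]_J\in\Aff(J).
\]
Choose $w_j$ as in (7.1) for $[a]_J-[a_j]_J$, and put $v_j=x_{t_{j-1}}+w_j$. We have
\begin{equation}\tag{7.2}
\lambda[a]_J\le\lambda(v_j)\le\lambda[a]_J+\eps h+\lambda(x_{t_{j-1}})-\lambda(x_{t_j}).
\end{equation}
By (d) and (e), the element $v=v_1\wedge\dots\wedge v_n$ lies in the fibre over $p[a]_J$. Averaging (7.2) over $j$ and using (5.1), we obtain
\[
\lambda(v)\le\lambda[a]_J+\eps h+\widehat c/n .
\]

For the lower bound, put $X=\sum_{i=1}^Nx_{i/(N+1)}$. The function $t\mapsto\lambda(x_t)$ is monotone, with oscillation at most $\widehat c$, and so $|\lambda(X)-N\lambda[a]_J|\le\widehat c$. If $Y$ is any sum of $N$ of the elements $v_j$, repetitions allowed, then $\lambda(X)\le\lambda(Y)+\widehat c$ by (7.2). Hence $X\le Y+c+z(h)$ by Corollary 6.2. By (e), the infimum of these sums $Y$ is $Nv$, and therefore $X\le Nv+c+z(h)$. This gives
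\[
\lambda[a]_J\le\lambda(v)+(2\widehat c+h)/N .
\]
Thus, for $n$ large, $\lambda(v)\approx_{2\eps}\lambda[a]_J$ for all $\lambda$.

Since $g$ has the form $[a]_J+f$, these two steps provide elements $u_m$ of the fibre over $p(g)$ with $\lambda(u_m)\approx_{\eps_m}\lambda(g)$, for any prescribed $\eps_m>0$. Choose $0<r_1<r_2<\cdots$ tending to $\frac12$, and then $\eps_m$ with $\eps_m+\eps_{m+1}\le r_{m+1}-r_m$. By Corollary 6.2, the sequence $u_m+z(r_mh)$ is increasing. Its supremum $y$ lies in the same fibre and satisfies $\lambda(y)=\lambda(g)+h/2$. The element $y+z(h/2)$ has the properties (1), (2), and (3).

It remains to prove the last assertion. Write $x=\sigma(s)=y+z(k)$ as in (3).

Suppose that $z(k_0)\le x$. Then $x$ is positive, and hence so is $p(g)$. Let $I$ be the ideal generated by $x$. The element $\pi_Iz(k)$ is invertible, hence compact, and so it equals $\pi_Iz((1-\eps)k)$ for some $\eps>0$. Cancelling, we get $\pi_Iz(\eps k)=0$, i.e., $J\subseteq I$. Therefore $I$ is the smallest ideal containing $J$ modulo which $p(g)$ vanishes. The function $h'=\widehat x$ has support $I$ and majorizes $k_0$. Applying (2) to the restrictions of rank functions on $R_I$, we see that $h'=g+h$ on $T(I)$. So $k_0\preceq s$.

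Conversely, suppose that $k_0\preceq s$, with $I$ and $h'$ as in the definition. Then $\pi_Ix=0$, and by (2) we have $d_\tau(x)=h'(\tau)$ on $T(I)$. Since $p(g)\ge0$, there is $c\ll\omega_J$ with $y+c\ge0$. The positive element $x+c$ generates an ideal containing $J$, and its image modulo $J$ is $p(g)$; it therefore generates $I$. By Theorem 6.1, $z(k_0)\le z(h')\le x$.
\end{proof}

\sect{8}
Not every element of $R$ is approximated by elements of the form $\sigma(s)$, but differences of such elements do suffice.

\thm{Theorem 8.1}{If $x'\ll x$ in $R$, then there are $s\in\Sigma$ and $h_0\ll h_1$ in $L(A)$ such that $x'+z(h_1)\le\sigma(s)\le x+z(h_0)$.}

\begin{proof}
Choose a positive element $e\in\rM_N(\tA)$, with scalar part of rank $n$, such that $x'\ll[e]-n[1]\le x$. Multiplying $e$ by a large number, we may suppose that its scalar part has no eigenvalue in $\mathopen{]}0,5]$ and that $x'\le[(e-5)_+]-n[1]$. With the notation $\cl{\,\cdot\,}$ referring to the spectrum of $\rC^*(1,e)$, put
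\[
x_q=\cl{\oo q\infty}-n[1],\qquad w_r=\cl{[0,r\mathclose{[}}-(N-n)[1]
\]
for $0\le q\le5$ and $0<r\le5$. Thus $x'\le x_5$ and $x_0\le x$. By (2.1),
\begin{equation}\tag{8.1}
x_q+w_r=\cl{\oo qr}\quad(q<r),\qquad x_5+w_5\le0 .
\end{equation}
Let $J$ and $J'$ be the ideals generated by $\cl{\oo03}$ and $\cl{\oo05}$. Let $\phi$ be the function which is $0$ on $[0,1]$, is $1$ from $2$ on, and is linear on $[1,2]$. Then $\phi(e)\in E(J)$ and $x_t(\phi(e))=x_{1+t}$. Put $g=[\phi(e)]_J$ and
\[
h=\tfrac14\widehat{\cl{\oo03}},\qquad h_0=\tfrac14\widehat{\cl{\oo{\tfrac74}3}},\qquad h_1=h+\tfrac12\widehat{\cl{\oo{\tfrac32}5}} .
\]
By (2.2), $h_0\ll h_1$. Take $s=(g,h)$, and write $\sigma(s)=y+z(k)$ with $\supp k=J$. By (8.1), the elements $x_q$ with $q<3$ lie in the fibre of $R_J$ over $p(g)$.

Let $\lambda$ be a rank function on $R_J$, and let $\mu$ be the measure on $\oo03$ defined by $\tau$ and $e$. Adding the bounded element $w_{5/2}$ and using (8.1), we find that $\lambda(x_0)-\lambda(g)=\int(1-\phi)\,d\mu$. Since $1-\phi\ge\frac14$ on $\mathopen{]}0,\frac74]$, it follows that
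\[
\lambda(\sigma(s))=\lambda(g)+h(\tau)\le\lambda(x_0)+h_0(\tau).
\]
The element $x_0+z(h_0)$ majorizes $x_2+\cl{\oo02}+z(h_0)$, and so it is $J$-full. By Corollary 6.2, $\sigma(s)\le x_0+z(h_0)$.

Now consider $\sigma(s)+w_5$, which vanishes modulo $J'$. For $\tau\in T(J')$, (8.1) gives
\[
d_\tau(\sigma(s)+w_5)=h(\tau)+\int_0^1d_\tau\cl{\oo{1+t}5}\,dt\ge h_1(\tau).
\]
Since $x_2$ is bounded in $R_J$, there is $c\ll\omega_J$ with $x_2\le y+c$. Then $\sigma(s)+w_5+c\ge z(k)+\cl{\oo25}$, which generates $J'=\supp h_1$. By Theorem 6.1, $z(h_1)\le\sigma(s)+w_5$. Adding $x_5$, we obtain $x_5+z(h_1)\le\sigma(s)$.
\end{proof}

\sect{9}
An AI algebra may have elementary subquotients, and it is then not pure. Some further datum is needed in general, since $\mathbb C$ and $\mathcal Z$ have the same invariant. Say that a trace $\tau$ is \emph{integral} if $d_\tau$ takes its values in $\{0,1,\dots,\infty\}$.

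Recall that a one-dimensional NCCW complex is an algebra
\[
D=\{(f,a)\in\rC([0,1],F)\oplus E:\ f(0)=\varphi_0(a),\ f(1)=\varphi_1(a)\},
\]
where $E$ and $F$ are finite-dimensional and $\varphi_0,\varphi_1:E\to F$ are homomorphisms. Inductive limits of such algebras have stable rank one. No assumption on K$_1$ is made in the following theorem.

\thm{Theorem 9.1}{Let $A$ and $B$ be inductive limits of sequences of one-dimensional NCCW complexes. Every isomorphism $\Inv(A)\to\Inv(B)$ under which the integral traces correspond induces an isomorphism $\Cu(A)\to\Cu(B)$. It is compatible with the given identifications of ideals, of traces, and of classes of projections.}

\begin{proof}
Let $\cQ$ be the universal UHF algebra. The algebra $A\otimes\cQ$ is pure and has stable rank one. The inclusion of $A$ identifies the cones of traces, and rationalizes the ordered groups $\rK_0(A/J)$. By Theorem 5.1 and the five lemma, it identifies $\hK(J\otimes\cQ)$ with $\hK(J)\otimes\mathbb Q$. So Theorem 4.1 provides an isomorphism $\Psi:\Cu(A\otimes\cQ)\to\Cu(B\otimes\cQ)$.

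By Theorem 3.1 of [2], the Cuntz semigroup of a complex $D$ consists of the pairs formed by a lower semicontinuous function $[0,1]\to\Cu(F)$ and an element of $\Cu(E)$, subject to the boundary conditions, with the pointwise order. In particular, the order is determined by the ranks in irreducible representations. Moreover, one can divide by an integer and round down in every irreducible representation at once. (The resulting function is still lower semicontinuous at the endpoints, since $\sum m_i\lfloor r_i\rfloor\le\lfloor\sum m_ir_i\rfloor$ for multiplicities $m_i$.)

Write $B=\varinjlim B_m$, and put $C_m=\Cu(B_m\otimes\rM_{m!})$. Regard $u\in C_m$ as the function $\pi\mapsto u(\pi)\in\frac1{m!}\{0,1,\dots,\infty\}$ which gives its normalized rank in the finite-dimensional representations of $B_m$. By the preceding paragraph, there is $\lfloor u\rfloor\in\Cu(B_m)\subseteq C_m$ with value $\lfloor u(\pi)\rfloor$ at each irreducible $\pi$.

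The semigroup $\Cu(B\otimes\cQ)$ is the inductive limit of the $C_m$ [8]. This means the following. If $u\ll v$ in the limit, then for some $m$ there are $w\ll w^+$ in $C_m$ whose images lie between $u$ and $v$. If $w\ll w^+$ in $C_m$, and $w^+\le w'$ holds in the limit for some $w'\in C_m$, then $w\le w'$ holds at a finite stage. It follows that $\Cu(B)$ is order embedded in $\Cu(B\otimes\cQ)$, as a subsemigroup closed under increasing suprema, and likewise for $A$.

By symmetry, it is enough to show that $\Psi$ maps $\Cu(A)$ into $\Cu(B)$. For this it suffices to find, whenever $x'\ll x$ in $\Cu(A)$, an element of $\Cu(B)$ between $\Psi x'$ and $\Psi x$.

Write $x=[e]$ and $x_q=[(e-q)_+]$, with $e$ scaled so that $x'\le x_5$. Put $d=\cl{\oo23}$ and $d^+=\cl{\oo14}$, and let $J$ be the ideal generated by $d$. Then $x_2$ is compact modulo $J$. Lift the corresponding class of projections over $B/J$ to elements $y\ll y^+$ of $\Cu(B_m)$, for some $m$. By Theorem 4.1,
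\[
\Psi x_2+\omega_J=y+\omega_J=y^++\omega_J .
\]
We also have $x_5\ll x_4\le x_2\le x_1\ll x_0$, $d\ll d^+$, and $x_4+d^+\le x_1$. So, after increasing $m$, there are $a,b,c,c^+,\delta\in C_m$ such that
\[
\Psi x_5\le a,\qquad b\le\Psi x_0,\qquad\Psi d\le\delta,\qquad c^+\le\omega_J
\]
in the limit, and
\[
c\ll c^+,\qquad a+\delta\le b,\qquad a\le y+c,\qquad y\le b+c
\]
in $C_m$. Let us show that $a\le\lfloor b\rfloor$ in $C_l$ for some $l\ge m$, the rounding being done at stage $l$. This will complete the proof.

If not, then for each $l\ge m$ there is an irreducible representation $\pi_l$ of $B_l$ such that $\lfloor b(\pi_l)\rfloor<a(\pi_l)$. Then $\delta(\pi_l)<1$. Also $c(\pi_l)\ne0$, since otherwise the integer $y(\pi_l)$ would lie between $a(\pi_l)$ and $b(\pi_l)$. Since $\delta$ and $c$ come from $C_m$, it follows that
\[
\delta(\pi_l)\le1-\frac1{m!},\qquad c(\pi_l)\ge\frac1{m!}.
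\]
Let $\rho$ be the representation of $B$ on the ultraproduct of the Hilbert spaces of the $\pi_l$, along a free ultrafilter, and put $\tau=\mathrm{Tr}\circ\rho$. This is an integral trace. The rank of a positive element $v$ under $\rho$ is at most the limit of its ranks under $\pi_l$, and at least the limit of the ranks of $(v-\eps)_+$. Hence $d_\tau(\delta)<1$ and $d_\tau(c^+)>0$.

The corresponding trace on $A$ is integral, and its value on $d$ is $d_\tau(\Psi d)\le d_\tau(\delta)<1$. This value is therefore $0$, and so $\tau$ vanishes on $J$. This contradicts $d_\tau(c^+)>0$.
\end{proof}

\sect{10}
Let us now show that the finer pairing is indispensable. By the \emph{classical invariant} let us mean the following data: the topological cone of traces, and hence the lattice of ideals; the scaled ordered K-theory of every subquotient, with all the maps of the six-term exact sequences; and the pairing of the K$_0$-group of every subquotient with its densely finite traces.

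\thm{Theorem 10.1}{There are unital AI algebras $A_s$, $0\le s\le\frac12$, with only finite-dimensional irreducible representations, which have isomorphic classical invariants and are mutually non-isomorphic. The same conclusions, apart from the one concerning representations, hold for the $\mathcal Z$-stable AI algebras $A_s\otimes\rM_{2^\infty}$. In each family, the Cuntz semigroups with the class of the unit are mutually non-isomorphic.}

\begin{proof}
Put $k_n=2n^3+2n-1$. Let $a^s_n\in\rM_{k_n}$ be a self-adjoint matrix with the simple eigenvalues $j/2n$, $0<j<2n$, the eigenvalue $0$ with multiplicity $n^3+\lfloor sn^2\rfloor$, and the eigenvalue $1$ with multiplicity $n^3-\lfloor sn^2\rfloor$. Let $A_s\subseteq\prod\rM_{k_n}$ be generated by $1$, the sequence $(a_n^s)$, and $\bigoplus\rM_{k_n}$. It is the closure of the increasing union of the subalgebras
\[
A_{s,m}\cong\rM_{k_1}\oplus\dots\oplus\rM_{k_m}\oplus\rC[0,1],
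\]
where $f\in\rC[0,1]$ stands for the tail $(f(a_n^s))_{n>m}$. So $A_s$ is a unital AI algebra, and its quotient by $\bigoplus\rM_{k_n}$ is $\rC[0,1]$. An ideal is specified by a set of indices $n$ and an open subset of $[0,1]$, the former being cofinite if the latter is non-empty.

Let us compare the traces for two parameters $s$ and $s'$. The cone $\QT(A_s)$ is the projective limit of the cones $\QT(A_{s,m})$ [10], which do not depend on $s$. The restriction map $P^s_{ml}$ from stage $l$ to stage $m$ adds to the trace on $\rC[0,1]$ multiples of the eigenvalue counting measures of the matrices $a^s_n$, $m<n\le l$. These measures for $s$ and for $s'$ are within a factor $1+2/n$ of each other. Hence
\[
P^s_{ml}\le(1+2/m)P^{s'}_{ml}\qquad\text{and}\qquad P^{s'}_{ml}\le(1+2/m)P^{s}_{ml}.
\]
For $\tau=(\tau_l)\in\QT(A_s)$, the traces $P^{s'}_{ml}\tau_l$ and $P^{s'}_{ml'}\tau_{l'}$ are therefore within a factor $1+2/l$ of each other when $l'>l$. So the formula $\Phi(\tau)_m=\lim_lP^{s'}_{ml}\tau_l$ defines a continuous linear map $\QT(A_s)\to\QT(A_{s'})$. Since $\Phi(\tau)_m$ is within a factor $1+2/m$ of $\tau_m$, the map defined in the same way in the opposite direction is inverse to $\Phi$, and $\Phi$ induces the evident bijection of ideals.

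Consider next a subquotient, with spectrum made up of a set $S$ of indices and a locally closed set $Z\subseteq[0,1]$. It is the inductive limit, over large $m$, of the subquotients
\[
\bigoplus_{n\in S,\ n\le m}\rM_{k_n}\oplus\rC_0(Z)
\]
of $A_{s,m}$. These algebras, and the six-term sequences relating them, do not depend on $s$. The only part of the connecting map which does is the component $\rC_0(Z)\to\rM_{k_{m+1}}$, present when $m+1\in S$. If $S$ is finite, this component is eventually absent. If $S$ is infinite, then $Z$ is open. In that case either $\rK_0(\rC_0(Z))=0$, or $Z=[0,1]$ and the component induces multiplication by $k_{m+1}$ on K$_0$.

So the inductive systems of scaled ordered K-groups do not depend on $s$. The K$_0$-groups are generated by projections from the finite stages, and on these $P^s_{ml}\tau_l$ and $P^{s'}_{ml}\tau_l$ agree. Hence $\Phi$ preserves the pairings, and the classical invariants are isomorphic. This persists on tensoring with $\rM_{2^\infty}$.

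Finally, let $D$ be $\mathbb C$ or $\rM_{2^\infty}$, and let $\theta:A_s\otimes D\to A_{s'}\otimes D$ be an isomorphism. The minimal non-zero ideals are the algebras $\rM_{k_n}\otimes D$, and they are mutually non-isomorphic because the $k_n$ are distinct odd numbers. So $\theta$ restricts to an automorphism $\theta_n$ of each of them. It also induces an automorphism of the quotient $\rC([0,1],D)$, which acts on the centre by a homeomorphism $\gamma$ of $[0,1]$. Thus
\[
\|\theta_n(a_n^s\otimes1)-\gamma(a_n^{s'})\otimes1\|\to0 .
\]
When this norm is less than $\frac14$, apply Corollary 9.1 of [6] and the unique tracial state of $\rM_{k_n}\otimes D$. It follows that the number of eigenvalues of $\gamma(a_n^{s'})$ above $\frac12$ lies between the numbers of eigenvalues of $a_n^s$ above $\frac34$ and above $\frac14$. The first number is $n^3\pm s'n^2+O(n)$, and the other two are $n^3-sn^2+O(n)$. Hence $s=s'$. The statement concerning Cuntz semigroups now follows from Theorem 12.1 of [6].
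\end{proof}

One can see directly how $\Inv$ detects $s$. Let $J$ be the ideal consisting of the elements which vanish at $0$ and $1$, and let $g\in\hK(J)$ lift the projection $(0,1)\in A_s/J=\mathbb C\oplus\mathbb C$. Functions in $\Aff(J)$ are $O(n)$ at the standard trace of $\rM_{k_n}$, while the image of $g$ in $\Aff(A_s)$ takes the value $n^3-sn^2+O(n)$ there.

\sect{11}
Theorem 9.1 leads to a classification in terms of K$_0$ and traces. For unital $A$, the class of the unit is an element of $\hK(0)=\rK_0(A)$.

\thm{Theorem 11.1}{Two unital AI algebras $A$ and $B$ are isomorphic if and only if there is an isomorphism $\Inv(A)\to\Inv(B)$ preserving the class of the unit. Two arbitrary separable AI algebras $A$ and $B$ are isomorphic if and only if there is such an isomorphism for $\tA$ and $\widetilde B$ under which the ideals $A$ and $B$ correspond.

The first statement also holds for unital inductive limits of one-dimensional NCCW complexes with trivial $\rK_1$, if the isomorphism of invariants is required to match the integral traces.}

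\begin{proof}
Necessity is clear. For the algebras in the last statement, every isomorphism of Cuntz semigroups preserving the class of the unit is induced by an isomorphism of the algebras [16]; for AI algebras this is Theorem 12.1 of [6]. So the last statement follows from Theorem 9.1. The second statement follows from the proof of the first, since the isomorphism obtained respects the given correspondence of ideals. It remains to show that, for an AI algebra $A$, the integral traces can be recognized in $\Inv(A)$.

Let $\tau$ be a trace, let $N$ be its kernel, and let $I$ be the ideal such that $\tau\in T(I)$. Both ideals are determined by the cone $\QT(A)$. We claim that $\tau$ is integral if and only if $I/N$ is a direct sum of simple ideals $I_j/N$, each having $\{0,1,2,\dots\}$ as its semigroup of classes of projections, and $\tau$ takes an integer value on each generator.

If $\tau$ is integral, then every positive element of the Pedersen ideal of $I/N$ generates a finite-dimensional hereditary subalgebra. So $I/N$ is a direct sum of elementary algebras, and the condition holds.

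Conversely, suppose that the condition holds, and let $q\in(I_j/N)\otimes\cK$ be a projection representing the generator. We may suppose that $q$ comes from a finite stage. The corner it determines is then the closure of an increasing union of unital subalgebras, each a finite direct sum of matrix algebras over algebras $\rC(X)$ with $X\subseteq[0,1]$ compact. Since $q$ is not a sum of two non-zero projections, these subalgebras are commutative. The corner is simple, and hence is $\mathbb C$. So each $I_j/N$ is elementary, and $\tau$ is integral.

The condition can be read in $\Inv(A)$. The classes of projections in question are the positive elements of the kernel of $\rK_0(A/N)\to\rK_0(A/I_j)$. To evaluate $\tau$ on one of them, lift it to $\hK(N)$, map the result into $\Aff(I_j)\subseteq\hK(I_j)$, and evaluate at $\tau$.
\end{proof}

It is now also apparent why the finer pairing did not arise in the earlier classifications. Suppose that every ideal $J$ of the AI algebra $A$ has $\rK_1(J)=0$, as is the case if $A$ has the ideal property. Then $\rK_0(A)\to\rK_0(A/J)$ is surjective. By Theorem 5.1, $\hK(J)$ is the pushout of the maps $\rK_0(J)\to\rK_0(A)$ and $\rK_0(J)\to\Aff(J)$. The second of these is the usual pairing, since $\rK_0(J)$ is generated by projections. For such algebras, therefore, $\Inv(A)$ is determined by the classical invariant.

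\end{document}
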